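\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=2.5cm,right=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ld}{\lambda}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}\ }
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
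\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Global controllability of the superlinear plate equation]{Global controllability in arbitrary time\\ of the superlinear plate equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{93B05, 93C20, 35L76, 74K20}
\keywords{semilinear plate equation, small-time global controllability, internal control, blow-up, Gaussian beams, averaging}

\begin{abstract}
We study the semilinear plate equation on a compact Riemannian manifold of dimension two or three, with hinged or clamped boundary conditions and a superlinear nonlinearity of polynomial growth which is odd to leading order. Both signs are allowed, so that uncontrolled solutions may blow up. First, we prove global approximate controllability in the energy space, in any time and from any nonempty open set. Second, when the equation has an equilibrium, we prove global exact controllability in any time larger than the control time of the linear plate, whatever the size of the data. This time is optimal. For polynomials, the results hold precisely when the degree is odd. The proof uses the nonlinearity to create forces outside the control region, through the interaction of two families of random high-frequency waves sent along billiard trajectories.
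\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(\M,g)$ is a smooth, compact, connected Riemannian manifold of dimension $d\in\{2,3\}$, whose boundary is smooth and may be empty, and $\Delta$ is its Laplace--Beltrami operator. Given a nonempty open set $\omega\subset\M$, we study the control system
\begin{align}\label{eq:nlp}
\left\{\begin{array}{rl}
\partial_t^2u+\Delta^2u+f(x,u)=\one_\omega\zeta &\ (t,x)\in[0,T]\times\Int(\M),\\
(u,\partial_tu)(0)=U_0 &\ x\in\M.
\end{array}\right.
\end{align}
On $\partial\M$ we impose either the \emph{hinged} conditions $u=\Delta u=0$ or the \emph{clamped} conditions $u=\partial_{\mathbf n}u=0$. The state $U=(u,\partial_tu)$ belongs to the energy space $X=\V\times L^2(\M)$, where $\V=H^2\cap H_0^1(\M)$ in the first case and $\V=H_0^2(\M)$ in the second one.

For $d=2$, the unknown is the deflection of a thin plate, $f$ is the reaction of its foundation and $\zeta$ is a load that we may choose on $\omega$. The model cases are the hardening (defocusing) law $f=u^3$ and the softening (focusing) law $f=-u^3$. Under the latter, large solutions can blow up.

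For hinged plates, Loyola \cite{Loy25} recently proved that \eqref{eq:nlp} is exactly controllable from any neighborhood of a set which observes the Schr\"odinger equation, provided $f$ is analytic and defocusing at infinity. That result is \emph{semiglobal}: the energy is first dissipated by a damping, so the control time depends on the size of the data. We ask whether any two states can be joined in a time fixed in advance, whether the sign of $f$ matters, and what remains true when $\omega$ satisfies no geometric condition. We answer these questions for the following class.

\begin{assum}\label{assumF}
The functions $f$ and $\partial_sf$ are continuous on $\M\times\R$. There exist $\varsigma\in\{-1,1\}$, $C,R_0>0$, $q\in\N$ and a continuous function $m:[0,\infty)\to[1,\infty)$ tending to $+\infty$ such that, for $x\in\M$ and $|s|\geq R_0$,
\begin{align*}
C^{-1}m(|s|)\leq\varsigma\,\frac{f(x,s)}{s}\leq Cm(|s|),\qquad |f(x,s)+f(x,-s)|\leq Cm(|s|),\qquad |\partial_sf(x,s)|\leq C|s|^q.
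\end{align*}
\end{assum}

Here are some nonlinearities satisfying Assumption~\ref{assumF}:
\begin{enumerate}
\item Every polynomial in $s$ of odd degree at least $3$, whose coefficients are continuous in $x$ and whose leading coefficient does not vanish.
\item Every odd function $f\in C^1(\R)$ such that $|f(s)/s|\to\infty$ and $f'$ has polynomial growth. For instance, $\pm|s|^{a}s$ and $\pm s\log^a(2+|s|)$ for any $a>0$.
\end{enumerate}

\subsection{Main results}
\subsubsection{Approximate controllability from any open set}
Our first result contains no condition on $\omega$, on $T$ or on the data.

\begin{theorem}\label{thm:approx}
Let $f$ satisfy Assumption~\ref{assumF}, let $\omega\subset\M$ be any nonempty open set and let $T>0$. For all $U_0,U_1\in X$ and $\veps>0$, there exists $\zeta\in C_c^\infty((0,T)\times\omega)$ such that the solution of \eqref{eq:nlp} exists on $[0,T]$ and satisfies $\norm{U(T)-U_1}_X<\veps$.
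\end{theorem}

Applying the theorem on consecutive time intervals, we see that a load acting on an arbitrarily small region can prevent blow-up forever, for any initial state. Second order equations behave differently. For the wave equation, Zuazua \cite{Zua93} showed that blow-up destroys controllability already for $f\sim-s\log^a|s|$ with $a>2$. See \cite{FZ00} for a related obstruction for the heat equation.

The mechanism is easiest to describe for $f=\pm u^3$. A wave of frequency $1/h$ travels at a speed of order $1/h$. It can therefore be emitted in $\omega$, follow a billiard trajectory and be absorbed in $\omega$ in a negligible time. We use two such waves.
\begin{enumerate}
\item A \emph{ribbon} has moderate amplitude, and alone has almost no effect. At one instant, it focuses on a thin crest of height $A\gg1$ above a short geodesic segment.
\item At that instant, a \emph{beam} $w$ of much larger frequency and amplitude runs along the trajectory which contains the segment. On average it acts as the potential $\pm3\,\E w^2$.
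\end{enumerate}
The plate then feels the force $\mp3\,\E w^2\,(u+A)$ on the segment, and only $\mp3\,\E w^2\,u$ on the rest of the trajectory. For large $A$ this is essentially an additive force, located on the segment, with the sign of our choice. We repeat the operation many times with independent random parameters, so that all other nonlinear effects cancel in the energy norm by a martingale estimate. This reproduces any force in a set slightly larger than $\omega$, and a connectedness argument then reaches all of $\M$. Probability only serves to prove existence: the control we obtain is deterministic.

\subsubsection{Exact controllability in the linear time}
We say that \eqref{eq:nlp} is \emph{globally exactly controllable in time $T$} if, for all $U_0,U_1\in X$, there is $\zeta\in L^2((0,T)\times\omega)$ such that the solution exists on $[0,T]$ and $U(T)=U_1$. Let $T^*(\omega)\in[0,+\infty]$ be the infimum of the times for which this holds when $f=0$. An \emph{equilibrium} is a time-independent solution of \eqref{eq:nlp} with $\zeta=0$. There is one if $f(\cdot,0)=0$. There is also one if $\varsigma=1$, by minimization of the potential energy, which is then coercive.

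\begin{theorem}\label{thm:exact}
Let $f$ satisfy Assumption~\ref{assumF} and suppose that there is an equilibrium. Then \eqref{eq:nlp} is globally exactly controllable in every time $T>T^*(\omega)$, and in no time $T<T^*(\omega)$.
\end{theorem}

For hinged plates, $T^*(\omega)\leq T_0$ as soon as the Dirichlet Schr\"odinger equation is observable in $L^2$ in time $T_0$ from an open set $\omega_0\Subset\omega$; see \cite{Leb92} and \cite[Proposition~5.2]{Loy25}. Thus Theorem~\ref{thm:exact} gives \emph{global exact controllability in arbitrarily small time} in each of the following cases:
\begin{enumerate}
\item $\omega_0$ satisfies the Geometric Control Condition \cite{Leb92};
\item $\M$ is a flat torus and $\omega$ is arbitrary \cite{Jaf90,AM14};
\item $\M$ is a Euclidean disk and $\omega$ meets its boundary \cite{ALM16};
\item $\M$ is a closed surface with Anosov geodesic flow and $\omega$ is arbitrary \cite{DJN22}.
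\end{enumerate}
For the nonlinearities of Assumption~\ref{assumF}, this removes three restrictions from \cite[Theorem~1.4]{Loy25}: the dependence of the time on the data, the sign condition and the analyticity.

\subsubsection{The role of parity}
Some condition relating the behaviors of $f$ at $+\infty$ and $-\infty$ is needed.

\begin{proposition}\label{prop:even}
Let $f$ be continuous and suppose that $f$ or $-f$ is bounded below by $c|s|^a-C$, with $c>0$ and $a>1$. If $\overline\omega\neq\M$, then for every $T>0$ there is $U_0\in X$ such that \eqref{eq:nlp} has no solution in $C^0([0,T],X)$, whatever the control.
\end{proposition}

Together, these statements settle the case of polynomials.

\begin{corollary}
Let $f=f(s)$ be a real polynomial of degree at least $2$ with $f(0)=0$, and let $\overline\omega\neq\M$. Then \eqref{eq:nlp} is globally approximately controllable in a given time $T>0$ if and only if the degree is odd. The same holds for global exact controllability in a given time $T>T^*(\omega)$.
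\end{corollary}

\subsubsection{Brief literature and further comments}\leavevmode
\step{Control of nonlinear plates}
Controllability in a fixed time was obtained by Lasiecka and Triggiani \cite{LT91} for globally Lipschitz nonlinearities, and by Zhang \cite{Zha01} for slightly superlinear ones. These proofs treat $f$ as a perturbation of a linear equation. For power nonlinearities, the results of Eller and Toundykov \cite{ET15} and of Loyola \cite{Loy25} go through stabilization and are semiglobal. The latter adapts a strategy of Joly and Laurent \cite{JL14}. We know of no earlier result giving controllability of all finite energy data in a fixed time, by a localized control, for a plate with a power nonlinearity of either sign.

\step{Origin of the ideas}
The closest work in spirit is that of Niu and Xiang \cite{NX26}, who prove small-time global exact controllability for the cubic Schr\"odinger equation on the circle. In a high-frequency version of Coron's return method \cite{Cor07}, they repeatedly emit and absorb a wave packet in the control region and let it act on the solution through the nonlinearity. Our beams follow the same principle. In \cite{NX26} the packet produces a transport term, which is combined with a damping and justified by WKB expansions and normal forms. Here the ribbons produce an additive force and the errors are removed by randomization. This is what allows caustics, reflections and non-polynomial nonlinearities.

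Enlarging a convex set of available forces by fast switching goes back to Agrachev and Sarychev \cite{AS05}. See \cite{BDP26} for a recent version on manifolds, where the controls are finite-dimensional but not localized. Interacting waves are used as artificial sources in inverse problems \cite{KLU18}. We also rely on Gaussian beams \cite{Ral82} and on an averaging principle of Khas'minskii type \cite{Kha66}.

\step{What is not covered}
The construction uses two orthogonal directions, so it does not apply when $d=1$. Assumption~\ref{assumF} excludes some nonlinearities allowed in \cite{Loy25}, for instance asymptotically linear or exponentially growing ones. Our controls are open-loop, and we do not estimate their cost.

\subsection{Outline of the article}
Section~\ref{sec:pre} collects the analytic and geometric tools. Ribbons and beams are built in Section~\ref{sec:waves}, and combined in Section~\ref{sec:force} to create forces outside the control region. The results stated above are proved in Section~\ref{sec:control}. Appendix~\ref{app:NL} contains the estimates on Gaussian averages of $f$.

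\section{Preliminaries}\label{sec:pre}

\subsection{Functional setting and stability}
We write $P=\partial_t^2+\Delta^2$. Let $\A$ be the self-adjoint operator on $L^2(\M)$ defined by the form $\norm{\Delta u}_{L^2}^2$ on $\V$, and set $\norm{u}_\V^2=\norm{\Delta u}_{L^2}^2+\norm{u}_{L^2}^2$. Since $d\leq3$, we have $\V\hookrightarrow C^{0,1/4}(\M)$. The embeddings $\V\hookrightarrow C^0(\M)$ and $L^2(\M)\hookrightarrow\V'$ are compact. The operator
\[
\bA=\begin{pmatrix}0&I\\-\A-I&0\end{pmatrix}
\]
is invertible and generates a unitary group on $X$. Solutions are understood through Duhamel's formula. As $u\mapsto f(\cdot,u)$ is Lipschitz from bounded sets of $\V$ into $L^2$, the equation
\begin{align}\label{eq:source}
Pu+f(x,u)=p,\qquad U(0)=U_0,
\end{align}
has a unique maximal solution for $U_0\in X$ and $p\in L^1(0,T;L^2)$.

To avoid blow-up in intermediate steps, we truncate the equation. Fix $T,R>0$ and set $\pi(s)=\max(-R,\min(s,R))$. For a measurable function $G(t,x,s)$, of class $C^1$ in $s\in[-R,R]$, and an interval $I$, let
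\[
\norm{G}_I=\int_I\Big\lVert\sup_{|s|\leq R}\big(|G|+|\partial_sG|\big)(t,\cdot,s)\Big\rVert_{L^2(\M)}dt,\qquad \norm{G}=\norm{G}_{(0,T)}.
\]
If $\norm{G}<\infty$, we denote by $V_G=(v,\partial_tv)$ the solution of
\begin{align}\label{eq:trunc}
\partial_t^2v+(\A+1)v=\pi(v)-G(t,x,\pi(v)),\qquad V_G(0)=U_0.
\end{align}
If $|v|\leq R$, this is the equation $Pv+G(t,x,v)=0$. For $Y=e^{-t\bA}V_G$, it takes the form $Y'=\mathcal F_G(t,Y)$. The map $\mathcal F_G(t,\cdot)$ is bounded and globally Lipschitz on $X$, with constants whose integrals over any interval $I$ are at most $C(|I|+\norm{G}_I)$. Hence $V_G$ exists on $[0,T]$, and Gr\"onwall's lemma gives
\begin{align}\label{eq:stab1}
\norm{V_G-V_{G'}}_{C^0([0,T],X)}\leq Ce^{C\norm{G}}\norm{G-G'}.
\end{align}
In the same way, if $V_{f-p}$ and $V_{f-p'}$ have initial data $U_0$ and $U_0'$, then
\begin{align}\label{eq:stab2}
\norm{V_{f-p}-V_{f-p'}}_{C^0([0,T],X)}\leq C\norm{U_0-U_0'}_X+C\sup_{t\leq T}\Big\lVert\int_0^te^{-t'\bA}(0,p-p')\,dt'\Big\rVert_X.
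\end{align}
The constants depend only on $\M$, $f$, $R$ and $T$. If $p-p'$ does not depend on time, the last integral equals $(I-e^{-t\bA})\bA^{-1}(0,p-p')$, whose norm is at most $2\norm{p-p'}_{\V'}$.

If \eqref{eq:source} has a solution $u$ on $[0,T]$, we may take $R>\norm{u}_{L^\infty}$. It follows that the solution persists on $[0,T]$, and changes little, under any perturbation for which the right-hand side of \eqref{eq:stab2} is small.

\subsection{An averaging lemma}
In the next estimate, only the mean of $G$ appears in the exponential.

\begin{lemma}\label{lem:avg}
Let $0=t_0<\dots<t_k=T$ and $I_j=(t_{j-1},t_j)$. Let $G$ be a random function whose restrictions to the intervals $I_j$ are independent, and suppose that
\[
\delta:=\sum_j\E\big(|I_j|+\norm{G}_{I_j}\big)^2\leq1.
\]
Then $\E\norm{V_G-V_{\E G}}_{C^0([0,T],X)}\leq Ce^{C\norm{\E G}}\delta^{1/2}$, where $C$ depends only on $\M$, $R$ and $T$.
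\end{lemma}

\begin{proof}
Let $Y$ and $\overline Y$ correspond to $G$ and $\E G$, and let $\mathcal N=\mathcal F_G-\mathcal F_{\E G}$. Then
\[
Y(t)-\overline Y(t)=\int_0^t\mathcal N(t',Y)\,dt'+\int_0^t\big(\mathcal F_{\E G}(t',Y)-\mathcal F_{\E G}(t',\overline Y)\big)dt'.
\]
By Gr\"onwall's lemma, it suffices to bound the expected supremum of the first integral by $C\delta^{1/2}$. Set $\eta_j=|I_j|+\norm{G}_{I_j}+\E\norm{G}_{I_j}$, so that $\sum_j\E\eta_j^2\leq4\delta$, and
\[
\xi_j=\int_{I_j}\mathcal N(t',Y(t_{j-1}))\,dt'.
\]
The field $\mathcal N$ is centered, and its restriction to $I_j$ is independent of the restriction of $G$ to $(0,t_{j-1})$. So the $\xi_j$ are martingale differences in $X$, with $\norm{\xi_j}_X\leq C\eta_j$. Moreover $\norm{Y(t')-Y(t_{j-1})}_X\leq C\eta_j$ on $I_j$. Therefore
\[
\sup_t\Big\lVert\int_0^t\mathcal N(t',Y)\,dt'\Big\rVert_X\leq\max_l\Big\lVert\sum_{j\leq l}\xi_j\Big\rVert_X+C\sum_j\eta_j^2+C\max_j\eta_j.
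\]
By Doob's inequality and the orthogonality of the $\xi_j$, the right-hand side has expectation at most $C(\delta^{1/2}+\delta)$.
\end{proof}

\subsection{Billiard trajectories}\label{s:billiard}
Let $\Omega\subset\Int(\M)$ be a nonempty open set. For a nonzero vector $z$ tangent to $\Int(\M)$, let $\al\mapsto x_z(\al)$ be the geodesic with initial velocity $z$, continued by specular reflection at the boundary. We use the following classical facts \cite[Chapter~6]{CFS82}, \cite[Section~1.3]{SV97}. For almost every $z$, the trajectory is defined on $\R$, its reflections are transversal, and there are finitely many of them in bounded time. The resulting flow preserves the Liouville measures of $T\M$ and of the unit bundle $S\M$.

We call $z$ \emph{returning} if there are $\al_-<0<\al_+$ such that $x_z$ is defined on $[\al_-,\al_+]$, has only finitely many reflections there, all transversal, and satisfies $x_z(\al_\pm)\in\Omega$. This is an open condition. A \emph{frame} is an orthonormal pair $\fe=(e,e^\perp)$ of vectors tangent at the same interior point.

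\begin{definition}
A point $x_0\in\Int(\M)$ is \emph{accessible from $\Omega$} if there is a frame $(e,e^\perp)$ at $x_0$ such that $e$ and $e^\perp$ are returning, and $x_e(\al)\neq x_0$ for all $\al\neq0$ in the interval $[\al_-,\al_+]$ associated with $e$.
\end{definition}

\begin{lemma}\label{lem:access}
If $\Omega\neq\Int(\M)$, there is an open set $O\subset\Int(\M)$, not contained in $\Omega$, in which the points accessible from $\Omega$ are dense.
\end{lemma}

\begin{proof}
By connectedness, $\Omega$ has a boundary point in $\Int(\M)$. Take a point of $\Omega$ close to it, and the largest open ball with this center which is contained in $\Omega$. The boundary of this small ball is smooth and contains a point $x_*\notin\Omega$. Since $d\geq2$, there is a frame at $x_*$ whose two vectors point strictly into the ball.

Let $\mathcal O$ be the open set of unit vectors whose geodesic enters $\Omega$ before meeting $\partial\M$. The frames with both vectors in $\mathcal O$ form an open set, whose projection $O$ on $\M$ is open and contains $x_*$. By Poincar\'e's recurrence theorem, almost every vector of $\mathcal O$ is returning. Also, almost no trajectory hits the boundary orthogonally, since such trajectories fill a set of dimension $d<2d-1$ in $S\M$. The maps $\fe\mapsto e$ and $\fe\mapsto e^\perp$ are submersions. So for almost every frame of our open set, $e$ and $e^\perp$ are returning and $x_e$ has no orthogonal reflection.

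Fix such a frame. If $x_e$ is periodic, choose $\al_+-\al_-$ equal to its least period. Suppose that $x_e(\al)=x_e(\al')\in\Int(\M)$ with $\al\neq\al'$ in $(\al_-,\al_+)$. The two velocities are not equal, by the choice of the interval. They are not opposite, since that would force an orthogonal reflection at time $(\al+\al')/2$. Such pairs $(\al,\al')$ are therefore isolated, hence countable. Consequently there are arbitrarily small $\al$ such that $x_e(\al)$ is visited only once during $[\al_-,\al_+]$. Parallel transport of the frame shows that these points are accessible.
\end{proof}

Let $z_0$ be returning. We associate with it a compact interval $J$, slightly larger than $[\al_-,\al_+]$, a smooth function $0\leq\chi\leq1$ supported in $J$ and equal to $1$ on $[\al_-,\al_+]$, and a small closed coordinate ball $K\subset T\M$ centered at $z_0$. We choose them so that the trajectories $x_z$, $z\in K$, have the same number of reflections on $J$, all transversal, and stay in a fixed compact subset of $\Omega$ for $\al\in J\setminus(\al_-,\al_+)$.

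Each of the finitely many geodesic arcs of $x_z$, prolonged in a closed extension of $\M$, depends smoothly on $(\al,z)$. Hence, for $z,z'\in K$, $\al\in J$, $x\in\M$ and $\delta,\rho>0$,
\begin{gather}
\dist(x_z(\al),x_{z'}(\al))\leq C|z-z'|,\qquad \meas\{\al'\in J:\dist(x,x_z(\al'))\leq\delta\}\leq C\delta,\label{eq:G1}\\
\meas\{z\in K:|z-z'|\leq\rho,\ \dist(x,x_z(\al))\leq\delta\}\leq C\rho^d\delta^d.\label{eq:G2}
\end{gather}
For \eqref{eq:G2}, note that the flow preserves the measure and maps $\{z\in K:|z-z'|\leq\rho\}$ into a bounded number of balls of radius $C\rho$ in $T\M$, one for each arc.

\subsection{Wave packets}
We first record that, if $\phi^0\in C_c^\infty(\Int(\M))$, the solution of $P\phi=0$ with data $(\phi^0,i\Delta\phi^0)$ is smooth and satisfies
\begin{align}\label{eq:L2}
\norm{\phi(t)}_{L^2}\leq2\norm{\phi^0}_{L^2}.
\end{align}
Indeed $\phi(t)=\cos(t\A^{1/2})\phi^0+i\A^{-1/2}\sin(t\A^{1/2})\Delta\phi^0$. The second term is bounded by duality, because $\norm{\Delta\psi}_{L^2}=\norm{\A^{1/2}\psi}_{L^2}$ for $\psi\in\V$.

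Let $(K,J,\chi)$ be as above. For a small $r>0$, fix an even function $\vartheta\in C_c^\infty((-r,r),[0,1])$ equal to $1$ on $[-r/2,r/2]$. For $z\in K$ and small $h>0$, let $\phi_z^h$ be the solution just described with
\begin{align}\label{eq:coherent}
\phi^0\big(\exp_{x_z(0)}\eta\big)=\vartheta(|\eta|)\exp\Big(\frac{i\inn{z,\eta}}{2h}-\frac{|\eta|^2}{h}\Big).
\end{align}
We set $\Phi_z^h(t,x)=\chi(t/h)\phi_z^h(t,x)$.

\begin{lemma}\label{lem:packet}
For every $k\in\N$, uniformly in $z\in K$, $\al\in J$ and small $h$,
\begin{align}
|\Phi_z^h(h\al,x)|&\leq C_k\big(1+h^{-1/2}\dist(x,x_z(\al))\big)^{-k},\label{eq:P1}\\
\norm{(P\Phi_z^h)(h\al)}_{L^2(\M\setminus\Omega)}&\leq C_kh^k.\label{eq:P2}
\end{align}
Moreover, $\norm{\Phi_z^h(h\al)}_{L^2}^2\geq ch^{d/2}$ for $|\al|\leq r$.
\end{lemma}

\begin{proof}
In the variable $\al=t/h$ we have $h^4P=(h^2\Delta-ih\partial_\al)(h^2\Delta+ih\partial_\al)$. We apply to the factor $h^2\Delta+ih\partial_\al$ the Gaussian beam construction \cite[Section~2]{Ral82}, which reads as follows.

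Let $x(\al)$ be a geodesic and let $\Sigma$ be a hypersurface of space-time, transversal to the ray $(\al,x(\al))$. On $\Sigma$, prescribe amplitudes and a phase. At the crossing point, the phase must be real, its differential must be the restriction of the covector $(-|\dot x|^2/4,\dot x/2)$, and its Hessian must have positive definite imaginary part. Then these data extend to a function $e^{i\Theta/h}\sum_jh^ja_j$ with $\im\Theta\geq c\dist(x,x(\al))^2$, such that the eikonal equation $\partial_\al\Theta+\inn{\nabla\Theta,\nabla\Theta}=0$ and the transport equations hold to any prescribed order on the ray. After a cutoff near the ray, it solves the equation up to any prescribed power of $h$, in any $C^l$ norm. The Taylor coefficients solve a Riccati equation and linear differential equations, so the bounds are uniform over compact smooth families of data.

We start from \eqref{eq:coherent} on $\{\al=0\}$ and proceed in both time directions. At a reflection point $(\al_1,x_1)$ we take $\Sigma=\R\times\partial\M$ and launch a beam along the next arc, with the same boundary phase.

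In the hinged case, we give it the opposite boundary amplitudes. The sum of the two beams then has negligible trace. So does its Laplacian, by the Schr\"odinger equation.

In the clamped case we add a third term, localized near $(\al_1,x_1)$, with the same boundary phase and associated with the other factor of $h^4P$. Let $x_d$ be the distance to the boundary and $\dot x'$ the tangential velocity. The eikonal equation $\partial_\al\Theta=\inn{\nabla\Theta,\nabla\Theta}$ has at $(\al_1,x_1)$ the simple root
\[
\partial_{x_d}\Theta=\tfrac i2\big(|\dot x|^2+|\dot x'|^2\big)^{1/2}.
\]
So the Taylor series of the phase and of the amplitudes at this point are determined by their boundary traces, and $\im\Theta\geq c\big(x_d+|\al-\al_1|^2+\dist(x,x_1)^2\big)$ nearby in $\R\times\M$. At each order in $h$, the two boundary conditions form a linear system for the traces of the reflected amplitude and of the third one. Its determinant is the difference of the two values of $\partial_{x_d}\Theta$. It does not vanish at $(\al_1,x_1)$, where one value is real and the other is not.

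By transversality, each term is bounded in $\M$ by $C\exp(-c\dist(x,x_z(\al))^2/h)$. Their sum satisfies the equation, the initial conditions and the boundary conditions up to an arbitrary power of $h$. After lifting the boundary errors, the energy estimate shows that it differs from $\phi_z^h$ by $O(h^k)$ in the energy norm, hence also in $L^\infty$. This gives \eqref{eq:P1}. It gives \eqref{eq:P2} as well, since $P\Phi_z^h=2h^{-1}\chi'\partial_t\phi_z^h+h^{-2}\chi''\phi_z^h$ and the ray lies in a compact subset of $\Omega$ on the support of $\chi'$. Finally, the lower bound holds because $a_0$ does not vanish on the first arc.
\end{proof}

\subsection{About the control strategy}
We keep track of the forces that can be imitated from $\Omega$. Functions on an open subset of $\M$ are extended by zero.

\begin{definition}
A source $p\in L^1(0,T;L^2(\M))$ is \emph{realizable from $\Omega$} if the following holds. For every solution $U\in C^0([0,T],X)$ of \eqref{eq:source} and every $\veps>0$, there is a source in $L^2((0,T)\times\Omega)$ whose solution, with the same initial data, exists on $[0,T]$ and ends within $\veps$ of $U(T)$. We denote by $\cR(\Omega)$ the set of time-independent $p\in L^2(\M)$ which are realizable for every $T>0$.
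\end{definition}

\begin{lemma}\label{lem:R}
The set $\cR(\Omega)$ contains $L^2(\Omega)$, is convex, and is closed in $L^2(\M)$ for the norm of $\V'$. If $\Omega'$ is open and $L^2(\Omega')\subset\cR(\Omega)$, then every source in $L^2((0,T)\times\Omega')$ is realizable from $\Omega$. In particular, $\cR(\Omega')\subset\cR(\Omega)$.
\end{lemma}

\begin{proof}
The inclusion is obvious. By \eqref{eq:stab2}, a source is realizable if it is a limit of realizable sources for the seminorm appearing there. This proves closedness.

A source which is piecewise constant in time with values in $\cR(\Omega)$ is realizable, by induction on the number of pieces. Indeed, the flow of the last piece is defined and continuous near the state at which this piece starts. We get close to that state by the induction hypothesis, and then apply the definition from the point we have reached.

Now let $p,p'\in\cR(\Omega)$ and $\ld\in(0,1)$. Let $p_k$ be $1/k$-periodic, equal to $p$ during a fraction $\ld$ of each period and to $p'$ otherwise. As $t\mapsto e^{-t\bA}(0,p-p')$ is continuous, $p_k$ converges to $\ld p+(1-\ld)p'$ for the seminorm of \eqref{eq:stab2}. This proves convexity. The last assertions follow from the density of step functions in $L^2(0,T;L^2(\Omega'))$.
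\end{proof}

\section{Ribbons and beams}\label{sec:waves}

Let $x_0$ be accessible from $\Omega$, with frame $\fe_0=(e_0,e_0^\perp)$. Let $(K_1,J_1,\chi_1)$ and $(K_2,J_2,\chi_2)$ be associated with $e_0^\perp$ and $e_0$ respectively, as in Section~\ref{s:billiard}. We may assume that $x_{e_0}$ visits $x_0$ only once during $J_2$. For a frame $\fe=(e,e^\perp)$ close to $\fe_0$, write $\gamma_\fe=x_e$, and let $z_\fe(y,\ld)$ be the parallel transport of $\ld e^\perp$ to $\gamma_\fe(y)$.

Fix a small $r>0$, such that in particular $\BB(x_0,10r)$ is a geodesically convex ball of $\Int(\M)$. Then fix a small closed ball $\mathcal K$ of frames centered at $\fe_0$ such that, for $\fe\in\mathcal K$:
\begin{itemize}
\item $e$ is interior to $K_2$ and $\dist(\gamma_\fe(0),x_0)<r$;
\item $z_\fe(y,\ld)\in K_1$ whenever $|y|\leq r$ and $|\ld-1|\leq r$;
\item $\gamma_\fe(J_2)\cap\BB(x_0,4r)\subset\gamma_\fe([-5r,5r])$.
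\end{itemize}
A \emph{random frame} is distributed according to a normalized smooth volume on $\mathcal K$. Constants may depend on all these choices.

\subsection{Ribbons}
A ribbon is a superposition of packets which cross $\gamma_\fe$ orthogonally at time $0$, with different speeds:
\[
\Psi_\fe(t,x)=h^{-1/2}\iint\vartheta(y)\,\vartheta(\ld-1)\,\Phi^h_{z_\fe(y,\ld)}(t,x)\,dy\,d\ld.
\]
The spread of the speeds is what keeps it bounded at caustics.

\begin{lemma}\label{lem:ribbon}
The following holds uniformly for $\fe\in\mathcal K$ and small $h$.
\begin{enumerate}[\rm(a)]
\item For all $(t,x)$ we have $|\Psi_\fe(t,x)|\leq C$ and, for a random frame, $\E|\Psi_\fe(t,x)|\leq Ch^{(d-1)/2}$.
\item The function $\Psi_\fe(0)$ is supported in $\BB(x_0,3r)$, and $\norm{\Psi_\fe(0)}_{L^1}\leq Ch^{d/2}$.
\item We have $|\nabla\Psi_\fe(0,x)|\leq C/h$, and $|\Psi_\fe(t,x)-\Psi_\fe(0,x)|\leq Ch$ for $0\leq t\leq h^6$.
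\item On $\gamma_\fe(J_2)$, the function $\Psi_\fe(0)$ is real and nonnegative. On $\gamma_\fe([-r/2,r/2])$ it is at least $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $x$, $\al=t/h\in J_1$ and $\delta>0$. Consider the set of $(y,\ld)$ such that $\dist(x,x_{z_\fe(y,\ld)}(\al))\leq\delta$. On it $\dist(x,\gamma_\fe(y))\leq2|\al|+\delta$, so $y$ lies in an interval of length $C(|\al|+\delta)$. For fixed $y$ we have
\[
x_{z_\fe(y,\ld)}(\al)=x_{z_\fe(y,1+r)}\big(\ld\al/(1+r)\big).
\]
By \eqref{eq:G1}, $\ld$ lies in a set of measure at most $C\min(1,\delta/|\al|)$. So our set has measure at most $C\delta$. By \eqref{eq:P1}, the double integral defining $\Psi_\fe$ is $O(h^{1/2})$, which is the first bound.

For fixed $y$, the map $(\fe,\ld)\mapsto z_\fe(y,\ld)$ is a submersion into $T\M$. So the image of $\PP\otimes d\ld$ has a bounded density. By \eqref{eq:P1} and \eqref{eq:G2} with $\rho$ of order one, $\E\int\vartheta(\ld-1)|\Phi^h_{z_\fe(y,\ld)}(t,x)|\,d\ld\leq Ch^{d/2}$. This is the second bound.

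(b) The support property is clear. In the coordinates of \eqref{eq:coherent}, the integral in $\ld$ has modulus at most $|\widehat\vartheta(\inn{z_\fe(y,1),\eta}/2h)|\,e^{-|\eta|^2/h}$. The integral of this function in $\eta$ is $O(h\cdot h^{(d-1)/2})$.

(c) At time $0$, the function $h\nabla\Phi_z^h$ also satisfies \eqref{eq:P1}, so the proof of (a) bounds the gradient. The energy estimate for $\partial_t\phi_z^h$ gives $\norm{\partial_t\phi_z^h(t)}_{L^\infty}\leq C\norm{\phi_z^h(0)}_{H^4}\leq Ch^{-4}$ for $|t|\leq1$. The second bound follows.

(d) By (b) and the choice of $\mathcal K$, we only have to consider the points $\gamma_\fe(y')$ with $|y'|\leq5r$. There $\eta=(y'-y)\dot\gamma_\fe(y)$ is orthogonal to $z_\fe(y,\ld)$. Both claims now follow from
\[
\Psi_\fe(0,\gamma_\fe(y'))=\Big(\int\vartheta\Big)\,h^{-1/2}\int\vartheta(y)\,\vartheta(y'-y)\,e^{-(y'-y)^2/h}\,dy.\qedhere
\]
\end{proof}

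\subsection{Beams}
Let $C_0-1$ be the Lipschitz constant in \eqref{eq:G1} for $K_2$. For small $\rho>0$, let $\T_\fe$ and $\T_\fe'$ be the $C_0\rho$-neighborhoods of $\gamma_\fe(J_2)$ and of $\gamma_\fe([-r/2,r/2])$. For a random frame and any $x\in\M$,
\begin{align}\label{eq:tube}
\PP(x\in\T_\fe)\leq C\rho^{d-1}.
\end{align}
Indeed, if $x\in\T_\fe$, then $\dist(x,\gamma_\fe(\al))\leq2C_0\rho$ for a set of $\al\in J_2$ of measure at least $\rho$. For each $\al$, this event has probability $O(\rho^d)$ by invariance of the Liouville measure on $S\M$. We conclude by Fubini's theorem.

We now fill the tube $\T_\fe$ with a Gaussian wave, whose wavelength $\hbar$ is much smaller than $\rho$.

\begin{lemma}\label{lem:beam}
There are $\ell,C_1,c>0$ with the following property. Let $\rho$ be small, let $\hbar$ be small enough depending on $\rho$, and let $\theta$ be a positive integer multiple of $\ell\hbar$. For each $\fe\in\mathcal K$ there is a centered real Gaussian field $w_\fe(t,x)$, which is almost surely smooth, satisfies the boundary conditions and is supported in $(0,\theta)\times\M$. Its restrictions to the consecutive time intervals of length $\ell\hbar$ are independent. Moreover, denoting by $\sigma_\fe^2(t,x)$ its variance,
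\begin{enumerate}[\rm(a)]
\item $\sigma_\fe^2(t,x)\leq C_1\one_{\T_\fe}(x)+\hbar$;
\item the set $Z_\fe=\{(t,x)\in(0,\theta)\times\T'_\fe:\sigma_\fe(t,x)\geq1\}$ has measure at least $c\,\theta\rho^{d-1}$;
\item $\E\norm{Pw_\fe(t)}_{L^2(\M\setminus\Omega)}^2\leq\hbar$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma=\{z\in K_2:|z-e|\leq\rho\}$, and let $(\varphi_k)$ be a real orthonormal basis of $L^2([0,1]\times\Sigma)$. Let $\xi_k,\xi_k'$ be independent standard Gaussian variables. With a constant $C_2$ to be chosen, put
\[
w(t,x)=C_2\,\rho^{-\frac{d+1}2}\hbar^{-\frac d4}\,\re\sum_k(\xi_k+i\xi_k')\int_0^1\!\!\int_\Sigma\varphi_k(a,z)\,\Phi_z^\hbar(t-\hbar a,x)\,dz\,da.
\]
By Parseval's identity, the series converges in mean square in every Sobolev space on $\R\times\M$, and
\[
\E\,w(\hbar\al,x)^2=C_2^2\,\rho^{-d-1}\hbar^{-d/2}\int_0^1\!\!\int_\Sigma|\Phi_z^\hbar(\hbar(\al-a),x)|^2\,dz\,da.
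\]
The field $w$ is supported in $|t|<\ell\hbar/2$ for a fixed $\ell$. We obtain $w_\fe$ by centering an independent copy of $w$ in each of the intervals of length $\ell\hbar$ which make up $(0,\theta)$. Property (c) follows from Parseval's identity and \eqref{eq:P2}.

By \eqref{eq:P1} and \eqref{eq:G2}, the integral over $\Sigma$ is at most $C\rho^d\hbar^{d/2}$. It is $O((\hbar^{1/2}/\rho)^k)$ for every $k$, unless $\al-a\in J_2$ and $\dist(x,\gamma_\fe(\al-a))<C_0\rho$. By \eqref{eq:G1}, these values of $a$ form a set of measure $O(\rho)$, which is empty if $x\notin\T_\fe$. This proves (a) with $C_1=CC_2^2$.

Let $|\al|\leq r/4$, $a\leq r/4$ and $z\in\Sigma$. The ball of radius $\rho$ centered at $x_z(\al-a)$ lies in $\T_\fe'$. By Lemma~\ref{lem:packet}, the integral of $|\Phi_z^\hbar(\hbar(\al-a))|^2$ over this ball is at least $c\hbar^{d/2}$. Since $\meas\Sigma\geq c\rho^{2d}$, we get
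\[
\int_{\T'_\fe}\E\,w(\hbar\al,x)^2\,dx\geq c\,C_2^2\rho^{d-1}.
\]
Now $\meas\T_\fe'\leq C\rho^{d-1}$ and the integrand is at most $CC_2^2$. So the integrand exceeds $c'C_2^2$ on a subset of $\T'_\fe$ of measure at least $c'\rho^{d-1}$, where $c'>0$ does not depend on $C_2$. Choosing $c'C_2^2=1$ gives (b).
\end{proof}

\subsection{Random superpositions}
We use many frames at the same time. Set
\begin{align}\label{eq:param}
L=\log(1/h),\qquad \rho=h/L,\qquad \tau=hL,\qquad N=\lfloor h^{-(d-1)/2}L^4\rfloor,\qquad \nu=N\rho^{d-1}.
\end{align}
Thus the tubes are thinner than the crest of a ribbon. The number $\nu$ measures the volume covered by $N$ tubes, and $\tau$ will be the time allotted to each repetition. Since $d\in\{2,3\}$, as $h\to0$ we have
\begin{align}\label{eq:small}
\nu\to0,\qquad \tau/\nu\leq Ch^{(3-d)/2}L^{d-4}\to0.
\end{align}
Let $\fe_1,\dots,\fe_N$ be independent random frames, and put
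\[
W=\re\sum_{i=1}^N\Psi_{\fe_i},\qquad n=\sum_{i=1}^N\one_{\T_{\fe_i}}.
\]
We denote by $W'$ and $n'$ the same sums over $i\geq2$. They are independent of $\fe_1$.

\begin{lemma}\label{lem:moments}
For every integer $k\geq1$, uniformly in $t$ and $x$,
\[
\E\,n(x)^k\leq C_k\nu,\qquad \E\norm{W(t)}_{L^k}^k\leq C_kh^{1/10}.
\]
The same bounds hold for $n'$ and $W'$.
\end{lemma}

\begin{proof}
Let $X_i$ be independent variables with values in $[0,C]$, and $a=\sum\E X_i$. Expanding the power gives $\E(\sum X_i)^k\leq C_k(a+a^k)$. Together with \eqref{eq:tube}, this proves the first bound.

Let $\Psi=\sum\Psi_{\fe_i}$. The same inequality and Lemma~\ref{lem:ribbon}(a) give $\E|\Psi(t,x)|^k\leq C_kL^{4k}$. By Lemma~\ref{lem:ribbon}(b), $\norm{\Psi(0)}_{L^1}\leq Ch^{1/2}L^4$. By \eqref{eq:L2} and the Cauchy--Schwarz inequality,
\[
\E\norm{\Psi(t)}_{L^2}^2\leq4\,\E\norm{\Psi(0)}_{L^2}^2\leq4\big(\E\norm{\Psi(0)}_{L^1}\big)^{1/2}\big(\E\norm{\Psi(0)}_{L^3}^3\big)^{1/2}\leq Ch^{1/4}L^8.
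\]
Writing $|\Psi|^k=|\Psi|\,|\Psi|^{k-1}$ and using Cauchy--Schwarz again, we get $\E\norm{\Psi(t)}_{L^k}^k\leq C_kh^{1/8}L^{4k}$. The proof for $n'$ and $W'$ is identical.
\end{proof}

\section{Forces outside the control region}\label{sec:force}

The following proposition is the main step of the article.

\begin{proposition}\label{prop:force}
Let $f$ satisfy Assumption~\ref{assumF} and let $x_0$ be accessible from $\Omega$. For every $a\in\R$ and every neighborhood of $x_0$, there exists $p\in\cR(\Omega)$ of constant sign, supported in this neighborhood, with $\int_\M p\,dx=a$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:waves}, with $r$ so small that $\BB(x_0,4r)$ lies in the given neighborhood. Fix $\Lambda>0$ and a sign $\pm$, and set $A=\pm L$. The symbols $o(\cdot)$ refer to the limit $h\to0$. We use the Gaussian average
\[
F(x,s;\sigma)=\E f(x,s+\sigma\xi),\qquad \xi\text{ a standard Gaussian variable},
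\]
and the function $\mu$ and the exponent $\kappa=q+2$ of Lemma~\ref{lem:F}. For each $h$, choose a number $B\geq1/h$ given by that lemma, so large that
\begin{align}\label{eq:theta}
\theta:=\frac{\Lambda\tau}{L\nu\mu(B)}\leq h^6.
\end{align}
We abbreviate $\mu(B)$ to $\mu$. For small $h$ we have $\mu\geq\mu\nu\geq\Lambda h^{-5}$. Finally, let $\hbar$ be such that Lemma~\ref{lem:beam} applies and $NB^2\hbar\leq1$. It will be taken smaller in Step~2.

\step{Step 1. Construction of the control}
A \emph{cycle} is the random function
\[
AW+B\sum_{i=1}^Nw_{\fe_i},
\]
where the beams $w_{\fe_i}$ are independent once the frames are given. It is supported in $|t|<C_3h$ for a fixed $C_3$. Given the frames, its value at $(t,x)$ is Gaussian with mean $AW$ and variance
\[
\sigma^2=B^2\sum_i\sigma_{\fe_i}^2\leq C_1B^2n+1.
\]
This variance vanishes for $t\notin(0,\theta)$.

Let $T,R>0$ and $U_0\in X$. For $1\leq j\leq T/\tau$, let $I_j=((j-1)\tau,j\tau)$, and let $I_j'$ be the concentric interval of length $\tau'=\tau-2C_3h$. For each $j$, take a cycle and translate it in time by a variable $t_j$ which is uniform in $I_j'$. All these choices are made independently. Let $S$ be the sum of the translated cycles, and define
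\[
G(t,x,s)=f(x,s+S(t,x))+\one_{\M\setminus\Omega}(x)\,PS(t,x).
\]
The function $S$ is smooth, satisfies the boundary conditions, and vanishes near $t=0$ and $t=T$. If $V_G=(v,\partial_tv)$ satisfies $|v|\leq R$, then
\begin{align}\label{eq:true}
u=v+S\quad\text{solves}\quad Pu+f(x,u)=\one_\Omega PS,
\end{align}
and $u$ has the same initial and final states as $v$. So it is enough to study $V_G$.

\step{Step 2. Averaging over the beams}
Fix the frames and the times $t_j$, and let $G_1$ be the expectation of $G$ with respect to the beams. We can partition $(0,T)$ into intervals $I$ of length at most $\ell\hbar$, on which the restrictions of $G$ are independent.

We have $|W|\leq CN$ and $\sigma^2\leq C_1B^2N+1$. By the polynomial growth of $f$ and $\partial_sf$, by \eqref{eq:P2} and by Lemma~\ref{lem:beam}(c), it follows that $\E\norm{G}_I^2\leq C'|I|^2$ and $\norm{G_1}\leq C'$. Here $C'$ depends on $h,B,R,T$, but not on $\hbar$, on the frames or on the times. Lemma~\ref{lem:avg} thus applies with $\delta=O(\hbar)$. We now fix $\hbar=\hbar(h)$ so small that
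\begin{align}\label{eq:first}
\E\norm{V_G-V_{G_1}}_{C^0([0,T],X)}\leq h
\end{align}
for all $R,T\leq1/h$, all $U_0$, and all frames and times.

From here until the last step, expectations are taken over the frames and the times. For $t\in I_j$ we can write
\begin{align}\label{eq:G1split}
G_1(t,x,s)=f(x,s)+(H+E)(t-t_j,x,s),
\end{align}
where, with $W$ and $\sigma$ those of the $j$-th cycle,
\begin{align*}
H(t,x,s)&=\one_{(0,\theta)}(t)\,F(x,s+AW;\sigma),\\
E(t,x,s)&=\one_{\R\setminus(0,\theta)}(t)\,f(x,s+AW)-f(x,s)+A\one_{\M\setminus\Omega}PW.
\end{align*}
On the last, incomplete interval we have $G_1=f$.

Let $Q=(1+L|W|)^\kappa$. By Lemma~\ref{lem:moments}, $Q$ is bounded in $L^k(\PP\otimes dx)$ for every finite $k$, uniformly in $t$ and $h$. As $E$ vanishes for $|t|>C_3h$, this and \eqref{eq:P2} give
\begin{align}\label{eq:E}
\E\norm{E}_\R^2\leq Ch^2.
\end{align}
Moreover $\sigma\leq1$ where $n=0$. So Lemma~\ref{lem:F} gives, for $|s|\leq R+L|W|$,
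\begin{align}\label{eq:Fn}
|F(x,0;\sigma)|+|\partial_sF(x,s;\sigma)|\leq C_4\,\mu\,n^\kappa+CQ,\qquad \varsigma\,\partial_sF(x,s;\sigma)\geq-CQ.
\end{align}
The constant $C_4$ does not depend on $R$, $T$ or $\Lambda$.

\step{Step 3. The mean force}
We compute $\E H(t,x,0)$ for $t\in(0,\theta)$. The remainders in this step are measured in $L^2(\M)$, uniformly in $t$. Write
\[
H(t,x,0)=F(x,0;\sigma)+\varsigma AWD,\qquad D=\varsigma\int_0^1\partial_sF(x,\ld AW;\sigma)\,d\ld,
\]
and let $D_+=\min\big(\max(D,0),C_4\mu n^\kappa\big)$. By \eqref{eq:Fn}, $|D-D_+|\leq CQ$. Hence, by Lemma~\ref{lem:moments},
\[
\E H(t,\cdot,0)=\varsigma A\,\E[WD_+]+O(\mu\nu).
\]
The variable $D_+$ vanishes where $n=0$, and the frames play symmetric roles. So
\[
\E[WD_+]=N\,\E\big[\one_{\T_{\fe_1}}WD_+/n\big].
\]
Let $\psi=\max(\re\Psi_{\fe_1}(0),0)$. Since $\rho/h=1/L$ and $\theta\leq h^6$, Lemma~\ref{lem:ribbon}(c),(d) shows that on $\T_{\fe_1}$
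\[
|W-\psi|\leq C/L+|W'|.
\]
On this set we also have $D_+/n\leq C_4\mu(1+n')^{\kappa-1}$. By independence and \eqref{eq:tube}, replacing $W$ by $\psi$ produces an error of at most
\[
C\mu\nu\,\E\big[(L^{-1}+|W'|)(1+n')^{\kappa-1}\big]\leq C\mu\nu\big(L^{-1}+(\E|W'|^2)^{1/2}\big),
\]
which is $o(\mu\nu)$ in $L^2(\M)$. In view of \eqref{eq:theta}, we have proved
\begin{align}\label{eq:EH}
\E H(t,\cdot,0)=\frac{\Lambda\tau}{\theta}\big(\pm\varsigma\,b_h(t,\cdot)+o(1)\big),\qquad b_h:=\frac{N}{\mu\nu}\,\E\big[\one_{\T_{\fe_1}}\psi\,D_+/n\big].
\end{align}
The same bounds show that $0\leq b_h\leq C$, and $b_h(t,\cdot)$ vanishes outside $\BB(x_0,3r)$.

Let us bound the mass of $b_h$ from below. Suppose that $(t,x)\in Z_{\fe_1}$, that $n'(x)=0$ and that $|W'(t,x)|\leq1$. For small $h$ we then have $\psi(x)\geq c$, $n(x)=1$, $B\leq\sigma\leq CB$ and $|AW|\leq CL\leq B/4$. By \eqref{eq:F3}, $D\geq c\mu-CL^\kappa$, and so $D_+\geq c'\mu$.

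The two conditions on $n'$ and $W'$ are independent of $\fe_1$, and they fail with probability at most $C\nu+\E|W'(t,x)|^2$. By Lemma~\ref{lem:beam}(b), \eqref{eq:tube} and Lemma~\ref{lem:moments}, for small $h$,
\begin{align}\label{eq:mass}
\int_0^\theta\!\!\int_\M b_h\,dx\,dt\geq\frac{cN}{\nu}\Big(\E\meas Z_{\fe_1}-C\rho^{d-1}\int_0^\theta\!\!\int_\M\big(\nu+\E|W'|^2\big)dx\,dt\Big)\geq c_*\theta.
\end{align}
The constant $c_*>0$ does not depend on $\Lambda$.

Define
\[
p_h=-\frac1{\tau'}\int_0^\theta\E H(t,\cdot,0)\,dt.
\]
This function does not depend on $T$, $R$ or $U_0$, and it is bounded in $L^2(\M)$ by \eqref{eq:EH}. From now on $h\to0$ along a sequence such that $p_h$ converges weakly in $L^2$, hence strongly in $\V'$, to some $p$. Since $\tau/\tau'\to1$, \eqref{eq:EH} and \eqref{eq:mass} give
\begin{align}\label{eq:p}
\mp\varsigma\,p\geq0,\qquad p=0\ \text{ outside }\BB(x_0,3r),\qquad \int_\M|p|\,dx\geq c_*\Lambda.
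\end{align}

\step{Step 4. Averaging over the frames and the times}
Let $G_2=\E G_1$. By \eqref{eq:G1split}, for $t\in I_j$,
\[
G_2(t,x,s)-f(x,s)=\frac1{\tau'}\int_\R\one_{I_j'}(t-t')\,\E(H+E)(t',x,s)\,dt'.
\]
We split the right-hand side into three contributions.
\begin{itemize}
\item By \eqref{eq:E}, the contribution of $E$ is $O(h)=o(\tau)$ in the norm $\norm{\cdot}_{I_j}$.
\item By \eqref{eq:Fn} and Lemma~\ref{lem:moments}, that of $H(t',x,s)-H(t',x,0)$ is $O(\theta\mu\nu)=O(\tau/L)$ in the same norm.
\item By \eqref{eq:EH}, that of $H(t',x,0)$ is bounded in $L^2(\M)$, uniformly in $t$. It equals $-p_h$ unless $t$ is within $Ch$ of an endpoint of $I_j$.
\end{itemize}
Summing over $j$, and adding the last interval, whose length is less than $\tau$, we obtain
\begin{align}\label{eq:G2lim}
\norm{G_2-(f-p_h)}\longrightarrow0.
\end{align}
In particular $\norm{G_2}$ is bounded.

We turn to the fluctuations. By \eqref{eq:Fn}, for $|s|\leq R$,
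\[
|H|+|\partial_sH|\leq C(1+L|W|)(\mu n^\kappa+Q).
\]
By symmetry, independence and the bound $|W|\leq C+|W'|$,
\[
\E\big[n^{2\kappa}(1+|W|)^2\big]=N\,\E\big[\one_{\T_{\fe_1}}n^{2\kappa-1}(1+|W|)^2\big]\leq C\nu\,\E\big[(1+n')^{2\kappa-1}(1+|W'|)^2\big].
\]
By Lemma~\ref{lem:moments}, the integral of the last expectation over $\M$ is bounded. Using \eqref{eq:E} and \eqref{eq:theta}, we deduce
\[
\E\norm{G_1}_{I_j}^2\leq C\tau^2+C\theta^2L^2\mu^2\nu\leq C\tau^2/\nu.
\]
The restrictions of $G_1$ to the intervals $I_j$ are independent, and there are at most $T/\tau$ of them. So Lemma~\ref{lem:avg} applies with $\delta\leq C\tau/\nu$. By \eqref{eq:small},
\begin{align}\label{eq:second}
\E\norm{V_{G_1}-V_{G_2}}_{C^0([0,T],X)}\longrightarrow0.
\end{align}

\step{Step 5. Conclusion}
Let $U=(u,\partial_tu)\in C^0([0,T],X)$ be any solution of \eqref{eq:source} with the force $p$ of Step~3. Take $R=\norm{u}_{L^\infty}+1$, so that $U=V_{f-p}$. By \eqref{eq:G2lim}, \eqref{eq:stab1} and \eqref{eq:stab2}, $V_{G_2}$ converges to $U$ in $C^0([0,T],X)$.

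For small $h$, \eqref{eq:second} lets us choose frames and times for which $V_{G_1}$ is close to $U$. Then \eqref{eq:first} lets us choose beams for which $V_G$ is close to $U$. In particular $|v|\leq R$, so that \eqref{eq:true} provides a source supported in $\Omega$ whose solution ends as close to $U(T)$ as we wish. Hence $p\in\cR(\Omega)$.

By \eqref{eq:p}, we can choose the sign and $\Lambda$ so that $a=\ld\int_\M p\,dx$ with $\ld\in[0,1]$. As $\cR(\Omega)$ is convex and contains $0$, the force $\ld p$ has the required properties.
\end{proof}

\section{Global controllability}\label{sec:control}

\subsection{Approximate controllability}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $\omega\subset\Int(\M)$.

\step{Step 1. Every force is realizable}
Let $\Omega$ be the union of all open sets $O\subset\Int(\M)$ such that $L^2(O)\subset\cR(\omega)$. It contains $\omega$. By a partition of unity, every function of $C_c^\infty(\Omega)$ is an average of finitely many functions supported in such sets. Lemma~\ref{lem:R} then gives $L^2(\Omega)\subset\cR(\omega)$, and therefore $\cR(\Omega)\subset\cR(\omega)$.

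Suppose that $\Omega\neq\Int(\M)$, and let $O$ be given by Lemma~\ref{lem:access}. Let $p\in C_c^\infty(O)$. Since $\V\hookrightarrow C^{0,1/4}(\M)$, the function $p$ is a limit in $\V'$ of Riemann sums $\frac1k\sum_{i=1}^ka_i\delta_{x_i}$ in which every $x_i$ is accessible from $\Omega$. By Proposition~\ref{prop:force} and the same embedding, each $a_i\delta_{x_i}$ is a limit in $\V'$ of elements of $\cR(\Omega)$. By Lemma~\ref{lem:R}, $p\in\cR(\Omega)$.

It follows that $L^2(O)\subset\cR(\Omega)\subset\cR(\omega)$. Hence $O\subset\Omega$, which is a contradiction. So $\Omega=\Int(\M)$, and by Lemma~\ref{lem:R} every source in $L^2((0,T)\times\M)$ is realizable from $\omega$.

\step{Step 2. Choice of a trajectory}
Let $u_{\mathrm{lin}}$ solve $Pu_{\mathrm{lin}}=0$ with data $U_0$. Choose $\varphi_0,\varphi_1\in D(\A)$ such that $(\varphi_0,\varphi_1)$ is within $\veps/2$ of $U_1-U_{\mathrm{lin}}(T)$ in $X$. Let $\beta(t)$ be smooth, equal to $0$ near $0$ and to $1$ near $T$. Then
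\[
u=u_{\mathrm{lin}}+\beta(t)\big(\varphi_0+(t-T)\varphi_1\big)
\]
starts at $U_0$, ends within $\veps/2$ of $U_1$, and solves \eqref{eq:source} with $p=Pu+f(x,u)\in L^2((0,T)\times\M)$. Step~1 provides a control in $L^2((0,T)\times\omega)$ such that $\norm{U(T)-U_1}_X<\veps$. By density and \eqref{eq:stab2}, it can be taken in $C_c^\infty((0,T)\times\omega)$.
\end{proof}

\subsection{Exact controllability}
We need one more known result, which is a special case of a theorem of Filippas, Laurent and L\'eautaud \cite[Section~1.3.5]{FLL24}. See \cite[Theorem~3.1]{Loy25} for this global form.

\begin{theorem}\label{thm:FLL}
Let $a\in L^\infty(\M)$ and let $I$ be an open interval. If $\varphi\in H^1_{\mathrm{loc}}(I;H^3_{\mathrm{loc}}(\Int(\M)))$ solves $P\varphi+a\varphi=0$ and vanishes on $I\times\omega$, then $\varphi=0$.
\end{theorem}

For real $a\in L^\infty(\M)$ and $T>0$, let $\cL_a:L^2((0,T)\times\omega)\to X$ map $\zeta$ to the final state of the solution of $Pu+au=\one_\omega\zeta$ with zero initial data. We will use the following fact. If $\mathcal C\subset L^2(\M)$ is compact, then the set
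\begin{align}\label{eq:compact}
\Big\{\int_0^Te^{(T-t)\bA}(0,p(t))\,dt\ :\ p\in C^0([0,T],\mathcal C)\Big\}
\end{align}
is relatively compact in $X$, since it lies in the closed convex hull of a compact set.

\begin{lemma}\label{lem:linear}
The operator $\cL_a$ has dense range. It is onto if and only if $\cL_0$ is onto.
\end{lemma}

\begin{proof}
By duality, a nonzero vector orthogonal to the range gives a nonzero solution $\varphi\in C^0([0,T],L^2)$ of $P\varphi+a\varphi=0$ which vanishes on $(0,T)\times\omega$. Its regularizations in time solve the same equation on smaller intervals. By ellipticity, they are smooth in time with values in $H^4_{\mathrm{loc}}$. They vanish by Theorem~\ref{thm:FLL}, so $\varphi=0$, a contradiction.

By Duhamel's formula and \eqref{eq:compact}, the operator $\cL_a-\cL_1$ is compact for every $a$. Hence so is $\cL_a-\cL_0$. A compact perturbation of a surjection has closed range, which proves the second claim.
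\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $u_*$ be an equilibrium.

\step{Step 1. Local control}
Let $T^*(\omega)<T_1<T$. The map $u\mapsto f(\cdot,u)$ is of class $C^1$ on $C^0([0,T_1]\times\M)$. So the map $(U_0,\zeta)\mapsto U(T_1)$ is defined and of class $C^1$ near $((u_*,0),0)$. Its differential in $\zeta$ at this point is $\cL_a$ with $a=\partial_sf(\cdot,u_*)$, which is onto by Lemma~\ref{lem:linear}. By the implicit function theorem, there is a ball $\mathcal N\subset X$ centered at $(u_*,0)$, any two points of which can be joined in time $T_1$.

\step{Step 2. Global control}
Let $U_0,U_1\in X$ and $T_2=(T-T_1)/2$, and write $\iota(u_0,u_1)=(u_0,-u_1)$. By Theorem~\ref{thm:approx}, both $U_0$ and $\iota U_1$ can be steered into $\mathcal N$ in time $T_2$. Reversing time in the second trajectory gives a controlled trajectory from a point of $\iota\mathcal N=\mathcal N$ to $U_1$. Step~1 joins the two pieces, and the total time is $T$.

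\step{Step 3. Optimality of the time}
We use a category argument in the manner of \cite{BMS82}. Suppose that every state can be reached from $0$ in time $T$, and let $\BB$ be the closed unit ball of $L^2((0,T)\times\omega)$. Sort the trajectories according to the size of $\zeta$ and of $\sup_t\norm{U(t)}_X$. Duhamel's formula and \eqref{eq:compact} then give
\[
X=\bigcup_{k\geq1}\big(k\cL_1\BB+\mathcal C_k\big),
\]
where each $\mathcal C_k$ is compact. These sets are closed, so by Baire's theorem one of them contains a ball. After translating $\mathcal C_k$, we get $c>0$ such that
\[
c\norm{\Phi}_X\leq k\norm{\cL_1^*\Phi}_{L^2}+\sup_{\Xi\in\mathcal C_k}|\inn{\Xi,\Phi}_X|\qquad\text{for all }\Phi\in X.
\]
Suppose that $\norm{\Phi_j}_X=1$ and $\cL_1^*\Phi_j\to0$. By Lemma~\ref{lem:linear}, $\cL_1^*$ is injective, so $\Phi_j$ tends weakly to $0$. The right-hand side above then tends to $0$, which is absurd. Thus $\cL_1^*$ is bounded below and $\cL_1$ is onto. By Lemma~\ref{lem:linear}, so is $\cL_0$, and therefore $T\geq T^*(\omega)$.
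\end{proof}

\subsection{Nonlinearities of constant sign at infinity}

\begin{proof}[Proof of Proposition~\ref{prop:even}]
We use the test function method \cite{MP01}. Changing $u$ into $-u$ if needed, we may assume that $f(x,s)\geq c|s|^a-C$. Let $\eta\geq0$ be smooth and compactly supported in $[0,T)\times(\Int(\M)\setminus\overline\omega)$, with $\eta(0,\cdot)\not\equiv0$. Set $\varphi=\eta^l$, where $l\geq4a/(a-1)$ is an integer. Any solution on $[0,T]$ with data $(0,u_1)$ satisfies
\[
\int_\M u_1\,\varphi(0,x)\,dx=\int_0^T\!\!\int_\M\big(f(x,u)\varphi+uP\varphi\big)\,dx\,dt.
\]
Since $|P\varphi|\leq C\eta^{l-4}$, Young's inequality gives $|uP\varphi|\leq c|u|^a\varphi+C$. So the right-hand side is bounded below by a constant which depends neither on $u$ nor on $\zeta$. This is impossible if $u_1$ is a large negative constant.
\end{proof}

\appendix

\section{Nonlinear estimates}\label{app:NL}

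Recall that $F(x,s;\sigma)=\E f(x,s+\sigma\xi)$, where $\xi$ is a standard Gaussian variable and $\sigma\geq0$. We set
\[
\mu(B)=\frac1B\int_0^Bm(y)\,dy,\qquad \mu(0)=m(0),\qquad \kappa=q+2.
\]
Under Assumption~\ref{assumF}, $\mu$ is continuous, tends to $+\infty$, and satisfies $\mu(B)\leq C(1+B)^q$. Since $m$ may oscillate, we select good amplitudes $B$ by the classical device of P\'olya peaks.

\begin{lemma}\label{lem:F}
Let $f$ satisfy Assumption~\ref{assumF}. There are arbitrarily large $B$ such that, for all $x\in\M$, $s\in\R$ and $\sigma\geq0$,
\begin{align}
|F(x,0;\sigma)|+|\partial_sF(x,s;\sigma)|&\leq C\mu(B)(1+\sigma/B)^\kappa\one_{\{\sigma>1\}}+C(1+|s|)^\kappa,\label{eq:F1}\\
\varsigma\,\partial_sF(x,s;\sigma)&\geq-C(1+|s|)^\kappa.\label{eq:F2}
\end{align}
Moreover, for every $C'\geq1$ there is $c>0$ such that
\begin{align}\label{eq:F3}
\varsigma\,\partial_sF(x,s;\sigma)\geq c\,\mu(B)-C(1+|s|)^\kappa\qquad\text{if }B\leq\sigma\leq C'B\text{ and }|s|\leq B/4.
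\end{align}
The constants $C$ and $c$ do not depend on $B$.
\end{lemma}

\begin{proof}
For large $B_0$, let $B$ maximize the function $y\mapsto\mu(y)(1+y/B_0)^{-q-1}$ on $[0,\infty)$. Then $\mu(B)\geq2^{-q-1}\mu(B_0)$, so $B\to\infty$ as $B_0\to\infty$. Furthermore,
\begin{align}\label{eq:peak}
\mu(y)\leq\mu(B)\max(1,y/B)^{q+1}\qquad\text{for all }y\geq0.
\end{align}
Let $\mathsf g_\sigma$ be the density of $\sigma\xi$. For $\sigma>0$, an integration by parts gives
\begin{align}\label{eq:ibp}
\partial_sF(x,s;\sigma)=\E\,\partial_sf(x,s+\sigma\xi)=\sigma^{-2}\int_\R(y-s)f(x,y)\,\mathsf g_\sigma(y-s)\,dy.
\end{align}

If $\sigma\leq1+|s|$, the first expression is $O((1+|s|)^q)$. If $\sigma>1+|s|$, we use the second one and the bound $|f(x,y)|\leq C(1+|y|)m(|y|)$. Integrating by parts and using \eqref{eq:peak}, we get
\[
|\partial_sF(x,s;\sigma)|\leq\frac C\sigma\int_0^\infty m(y)e^{-y/\sigma}\,dy=C\int_0^\infty y\,\mu(\sigma y)e^{-y}\,dy\leq C\mu(B)(1+\sigma/B)^{q+1}.
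\]
Since $\xi$ is symmetric, the bound on the even part of $f$ gives $|F(x,0;\sigma)|\leq C\,\E\,m(\sigma|\xi|)$. This is bounded if $\sigma\leq1$, and is controlled by the same integral otherwise. We have proved \eqref{eq:F1}, and also \eqref{eq:F2} for $\sigma\leq1$.

The function $\varsigma(y-s)f(x,y)$ is nonnegative for $|y|\geq\max(|s|,R_0)$, and is $O((1+|s|)^{q+2})$ elsewhere. With \eqref{eq:ibp}, this proves \eqref{eq:F2} for $\sigma>1$.

Finally, suppose that $B\geq2R_0$ and that the conditions in \eqref{eq:F3} hold. For $y\in[B/2,B]$ we have $\varsigma(y-s)f(x,y)\geq cB^2m(y)$ and $\mathsf g_\sigma(y-s)\geq c/B$. So this interval contributes to $\varsigma\,\partial_sF$ at least
\[
\frac cB\int_{B/2}^Bm(y)\,dy=c\big(\mu(B)-\tfrac12\mu(B/2)\big)\geq\frac c2\,\mu(B),
\]
where we used \eqref{eq:peak}. The rest of the integral is bounded below as before, and \eqref{eq:F3} follows.
\end{proof}

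\end{document}
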